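\documentclass[11pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{op}[theorem]{Open Problem}
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}
\newtheorem{bigprop}[bigthm]{Proposition}
\setenumerate{label={\rm(\alph*)}}
\newcommand{\R}{\mathbb R}\newcommand{\T}{\mathbb T}\newcommand{\Z}{\mathbb Z}
\newcommand{\B}{\mathbb B}\newcommand{\V}{\mathbb V}\newcommand{\W}{\mathbb W}
\newcommand{\A}{\mathcal A}\newcommand{\K}{\mathcal K}\newcommand{\e}{\varepsilon}
\newcommand{\D}{\mathrm D}\newcommand{\dif}{\,\mathrm d}
\newcommand{\RH}[1]{\textup{(RH$_{#1}$)}}
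\DeclareMathOperator{\Div}{Div}\DeclareMathOperator{\Curl}{Curl}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\inter}{int}

\title{The maximal gain of integrability in nonlinear elliptic estimates}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider fields with values in a convex cone that avoids the wave cone of a linear differential operator $\A$. Guerra, Rai\c t\u a and Schrecker conjectured that the Sobolev-type estimates for such fields are governed by a single exponent $q_{\max}$. We prove this for all constant rank operators, of any order. Our estimates hold also at the critical Sobolev exponent and slightly beyond $q_{\max}$, and for first order operators they include the critical estimate with $L^1$ data. We identify $q_{\max}$ as the largest degree of a positive, homogeneous, $\A$-quasiconcave integrand. Without the constant rank condition the conjecture is false, but some gain of integrability persists for every operator and every closed convex cone that avoids its wave cone.
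\end{abstract}

\maketitle

\section{Introduction}

\subsection{Nonlinear elliptic estimates}

Let $\A=\sum_{|\alpha|=\ell}A_\alpha\partial^\alpha$ be a homogeneous operator of order $\ell\ge1$ on $\R^n$, $n\ge 2$, with constant coefficients $A_\alpha\in\mathrm{Lin}(\V,\W)$, where $\V,\W$ are finite-dimensional real inner product spaces. The obstruction to controlling $v$ by $\A v$ is the \emph{wave cone}
$$\Lambda_\A=\bigcup_{\xi\neq0}\ker\A(\xi),\qquad \A(\xi)=\sum_{|\alpha|=\ell}\xi^\alpha A_\alpha .$$
Control may be restored if the values of $v$ are confined to a cone $\K$ which stays away from $\Lambda_\A$. One then looks for estimates on the unit ball of the form
\begin{equation}\label{eq:ball}
\|v\|_{L^q(\B^n)}\le C\|\A v\|_{L^p(\B^n)}\quad\text{for }v\in C_c^\infty(\B^n,\K).
\end{equation}
The model is Serre's inequality for the divergence of positive symmetric matrix fields \cite{Serre}. Guerra, Rai\c t\u a and Schrecker \cite{GRS} proved \eqref{eq:ball} for $\Div$, $\Div^2$ and $\Curl$ on subcones of the G\aa rding cones or of their duals, by means of $k$-Hessian equations. In these examples the gain of integrability stops at a finite exponent which depends on the cone, and they proposed that this is the general picture.

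Fix a nonempty open convex cone $\K^o\subset\V$ with $\K^o\cap\Lambda_\A=\emptyset$. We call a closed convex cone $\K\ne\{0\}$ \emph{admissible} if $\K\subset\K^o\cup\{0\}$. We write $p^{*\ell}=\frac{np}{n-\ell p}$ if $p<n/\ell$, $p^{*\ell}=\infty$ otherwise, and $p^*=p^{*1}$.

\begin{conjecture}[{\cite[Conjecture 1.1]{GRS}}]\label{conj}
Some $q_{\max}\in[1,\infty]$ has both of the following properties. If $1\le p<n$, $q\le q_{\max}$ and $q<p^{*\ell}$, then \eqref{eq:ball} holds for every admissible cone. If $q>q_{\max}$, then \eqref{eq:ball} with $p=\infty$ fails for some admissible cone.
\end{conjecture}

We define our candidate for the exponent using only periodic $\A$-free fields. A cone $\K$ \emph{satisfies} \RH{r} if there is a constant $C$ such that
$$\|v\|_{L^r(\T^n)}\le C\|v\|_{L^1(\T^n)}\quad\text{for all }v\in C^\infty(\T^n,\K)\text{ with }\A v=0,$$
and we set
\begin{equation}\label{eq:qmax}
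q_{\max}=q_{\max}(\A,\K^o)=\sup\{r\in[1,\infty):\text{every admissible cone satisfies \RH{r}}\}.
\end{equation}
Recall that $\A$ has \emph{constant rank} if the rank of $\A(\xi)$ is the same for all $\xi\ne0$. Our main result is the following.

\begin{bigthm}\label{thm:main}
Let $\A$ have constant rank. Then Conjecture \ref{conj} holds with the exponent \eqref{eq:qmax}. More precisely:
\begin{enumerate}
\item For every admissible cone $\K$ there is $\bar q>q_{\max}$ (with $\bar q=\infty$ if $q_{\max}=\infty$) such that, whenever $1<q<\bar q$,
\begin{equation}\label{eq:neg}
\|v\|_{L^q(\R^n)}\le C\|\A v\|_{\dot W^{-\ell,q}(\R^n)}\quad\text{for }v\in C_c^\infty(\R^n,\K).
\end{equation}
In particular \eqref{eq:ball} holds if $p\ge1$ and $1\le q<\min\{\bar q,p^{*\ell}\}$, and if $p>1$ and $p^{*\ell}<\bar q$ we have the critical estimate
\begin{equation}\label{eq:crit}
\|v\|_{L^{p^{*\ell}}(\R^n)}\le C\|\A v\|_{L^p(\R^n)}\quad\text{for }v\in C_c^\infty(\R^n,\K).
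\end{equation}
\item If $q>q_{\max}$, then \eqref{eq:ball} with $p=\infty$ fails for some admissible cone.
\end{enumerate}
\end{bigthm}

For linear constraints, the validity of \eqref{eq:crit} at $p=1$ depends on the cancellation condition of Van Schaftingen \cite{VS}. For first order operators and admissible cones no such condition is needed.

\begin{bigthm}\label{thm:endpoint}
Let $\A$ be a first order operator of constant rank with $q_{\max}\ge\frac n{n-1}$. Then, for every admissible cone $\K$,
$$\|v\|_{L^{\frac n{n-1}}(\R^n)}\le C\|\A v\|_{L^1(\R^n)}\quad\text{for }v\in C_c^\infty(\R^n,\K).$$
\end{bigthm}

Thus, if $\ell=1$, $\A$ has constant rank and $1\le p<n$, the Sobolev inequality \eqref{eq:crit} holds for all admissible cones if and only if $p^*\le q_{\max}$.

Theorem \ref{thm:main} shows that \eqref{eq:qmax} agrees with the exponents computed in \cite[Theorems B, C and D]{GRS}. Let $\Gamma_k$, $2\le k\le n$, be the cone of symmetric matrices for which the first $k$ elementary symmetric functions of the eigenvalues are nonnegative, and let $\Gamma_k^*$ be its dual. We obtain the following ranges, where $\delta>0$ depends on the admissible cone.
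\begin{center}
\renewcommand{\arraystretch}{1.35}
\begin{tabular}{|c|c|c|c|}\hline
$\A$&$\K^o$&$q_{\max}$&\eqref{eq:crit} holds for\\\hline\hline
$\Div$&$\inter\Gamma_k^*$&$\frac k{k-1}$&$p\ge1$, \ $p^*<\frac k{k-1}+\delta$\\\hline
$\Curl$&$\inter\Gamma_k$&$k$&$p\ge1$, \ $p^*<k+\delta$\\\hline
$\Div^2$&$\inter\Gamma_k^*$&$\frac k{k-1}$&$p>1$, \ $p^{*2}<\frac k{k-1}+\delta$\\\hline
\end{tabular}
\end{center}
For $k<n$, Theorems B and C of \cite{GRS} reach the exponent $q_{\max}$ only on a ball and with $p^*>q_{\max}$. The failure of the critical estimate shown there concerns fields that approach $\partial\Gamma_k^*$, and so does not conflict with the table.

We next drop the constant rank condition, and we also allow cones which contain lines.

\begin{bigthm}\label{thm:general}
Let $\A$ be any homogeneous constant coefficient operator and let $\K\subset\V$ be a closed convex cone. The following are equivalent:
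\begin{enumerate}
\item $\K\cap\Lambda_\A=\{0\}$;
\item there is $\bar q>1$ such that \eqref{eq:neg} holds for all $q\in(1,\bar q)$;
\item \eqref{eq:neg} holds for some $q\in(1,\infty)$.
\end{enumerate}
In this case there is $q>1$ such that every $\A$-free measure on an open set, with polar in $\K$, has a density in $L^q_{\mathrm{loc}}$.
\end{bigthm}

The sharp description in Theorem \ref{thm:main}, on the other hand, does not survive.

\begin{bigprop}\label{prop:false}
Conjecture \ref{conj} is false for a first order operator on $\R^3$ which does not have constant rank.
\end{bigprop}

The closest earlier result is due to Gennaioli and Rindler \cite[Theorem 1.8]{GR}. As an application of their solution of the vanishing mass conjecture, they prove $L^q$ bounds, for some $q>1$, for $\A$-free measures with polar in a pointed convex cone avoiding $\Lambda_\A$. There $\A$ is of \emph{first order} and of constant rank. For general operators of higher order, the results we know of, which quantify the theorem of De Philippis and Rindler \cite{DR}, require the cone to be thin; see \cite{ADHRS} and \cite{AA}. Theorem \ref{thm:general} removes these restrictions from the higher integrability statement, and Theorems \ref{thm:main} and \ref{thm:endpoint} give the optimal range of exponents.

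For $\Div^2$ on positive matrices, higher integrability goes back to Fabes and Stroock \cite{FS}. The sharp exponent for Pucci's cones was recently found in all dimensions by Chen, Trudinger and Wang \cite{CTW} and by Hung and Wu \cite{HW}. Our results are of a different kind: they do not compute $q_{\max}$ for new cones.

\subsection{The case of exact constraints: quasiconcavity}

Each of the examples in the table comes with a homogeneous integrand which is quasiconcave on the cone, such as $\det^{1/(n-1)}$ in Serre's case; see \cite[Section 1.2]{GRS}. Such an integrand always exists, including at the limiting exponent.

\begin{bigthm}\label{thm:qc}
Let $\A$ have constant rank and let $1\le r<\infty$. Then $r\le q_{\max}$ if and only if there is a continuous, positively $1$-homogeneous $G\colon\K^o\to(0,\infty)$ such that
\begin{equation}\label{eq:qc}
\int_{\T^n}G(v)^r\dif x\le G\Big(\int_{\T^n}v\dif x\Big)^r\quad\text{for }v\in C^\infty(\T^n,\K^o)\text{ with }\A v=0.
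\end{equation}
In particular, if $q_{\max}<\infty$, the supremum in \eqref{eq:qmax} is attained.
\end{bigthm}

\subsection{Ideas of proof and open problems}

The proofs use no auxiliary nonlinear equation. They have three ingredients.
\begin{enumerate}
\item \emph{The Poisson flow.} To obtain a first gain, we show that the length of the harmonic extension of $v$ can vary only as much as its direction does. The use of a semigroup together with convexity in this problem is due to Gennaioli and Rindler \cite{GR}, who work with the heat flow. The Poisson kernel has the advantage that it dominates its own derivatives even after a singular integral is applied to them. This makes the order of $\A$ irrelevant.
\item \emph{Mollification at a variable scale.} This operation preserves convex cones and almost commutes with the projection onto $\A$-free fields, with an error that can be absorbed by enlarging the cone. Variable mollification was used to truncate gradients under convex constraints by M\"uller \cite{Mul}.
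\item \emph{Duality.} The main difficulty is to pass from exact to approximate solutions without losing in the exponent. We dualize \RH{r} and truncate the resulting dual field. The idea of applying a Calder\'on--Zygmund decomposition on the dual side comes from Bourgain \cite{Bou}, and a model for this step is the passage from the maximum principle to $W^{2,p}$ estimates in \cite{Esc}. We conclude with a good-$\lambda$ argument in the style of Caffarelli and Peral \cite{CP}.
\end{enumerate}
We leave two questions open. The first is suggested by the examples of \cite{GRS}.

\begin{op}
When can $G$ in Theorem \ref{thm:qc} be chosen concave, and when is $q_{\max}$ determined by concavity along $\Lambda_\A$ alone?
\end{op}

\begin{op}
For which operators of order $\ell\ge2$ and which cones does \eqref{eq:crit} hold with $p=1$?
\end{op}
Remark \ref{rmk:higher} shows that the answer does not depend only on $q_{\max}$.

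\subsection{Outline of the paper}
Section \ref{sec:not} fixes notation and recalls standard facts. Section \ref{sec:exact} treats periodic $\A$-free fields, and contains the proofs of Theorem \ref{thm:qc} and Theorem \ref{thm:main}(b). Section \ref{sec:moll} introduces the mollification. Theorem \ref{thm:main}(a) is proved in Section \ref{sec:est} and Theorem \ref{thm:endpoint} in Section \ref{sec:end}. Section \ref{sec:gen} proves Theorem \ref{thm:general} and Proposition \ref{prop:false}.

\section{Notation}\label{sec:not}

Functions on $\T^n=\R^n/\Z^n$ are identified with periodic functions on $\R^n$. We write $\|\cdot\|_s$ for the $L^s$ norm over $\T^n$ or $\R^n$, as the context requires, and $s'$ for the conjugate exponent. Cubes have sides parallel to the axes, $l(Q)$ is the side length of $Q$, $tQ$ is its concentric dilate, and $(u)_Q$ is the average of $u$ over $Q$. The Hardy--Littlewood maximal operator is $M$, and $M_su=(M|u|^s)^{1/s}$. For maximal functions, multipliers and Whitney cubes we refer to \cite{Stein}.

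\emph{Cones.} A closed convex cone $\K$ is \emph{pointed} if $\K\cap(-\K)=\{0\}$. In that case there is a linear functional $\rho=\langle a,\cdot\rangle$ with
\begin{equation}\label{eq:rho}
|z|\le\rho(z)\le C|z|\quad\text{on }\K,
\end{equation}
so that $\int|u|\dif\mu\le C|\int u\dif\mu|$ for $\K$-valued $u$ and positive measures $\mu$. Admissible cones are pointed, since $0\notin\K^o$. We write $\K\Subset\K'$ if $\K\setminus\{0\}\subset\inter\K'$. Then there is $\sigma\in(0,\frac12]$ such that
\begin{equation}\label{eq:sigma}
z\in\K,\quad|z'-z|\le\sigma|z|\quad\implies\quad z'\in\K'.
\end{equation}
By thickening the compact convex set $\K\cap\{\rho=1\}$, we see that every admissible $\K$ satisfies $\K\Subset\K'$ for some admissible $\K'$, and that between any two such cones there is a third. By mollification, \RH{r} extends to $\A$-free fields in $L^1(\T^n,\K)$.

\emph{Negative norms.} We put $\Div^\ell f=\sum_{|\alpha|=\ell}\partial^\alpha f_\alpha$ and, for $1<q<\infty$,
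$$\|h\|_{\dot W^{-\ell,q}}=\inf\{\|f\|_q:h=\Div^\ell f\}\approx\sup\Big\{\int\langle h,\phi\rangle:\phi\in C_c^\infty,\ \|\D^\ell\phi\|_{q'}\le1\Big\}.$$
If $h\in C_c^\infty(\B^n)$ annihilates the polynomials of degree less than $\ell$, as $h=\A v$ does for $v\in C_c^\infty(\B^n)$, then the Poincar\'e--Sobolev inequality gives
\begin{equation}\label{eq:poinc}
\|h\|_{\dot W^{-\ell,q}}\le C\|h\|_p\quad\text{for }p\ge1,\ 1<q<p^{*\ell}.
\end{equation}

\emph{Constant rank operators.} If $\A$ has constant rank, the Moore--Penrose inverse $\A(\xi)^\dagger$ is smooth for $\xi\ne0$. Let $\mathcal G$ be the multiplier on $\T^n$ with symbol $(2\pi i)^{-\ell}\A(\xi)^\dagger$, set to zero at $\xi=0$, and let
$$\Pi=\mathcal G\A,\qquad\Pi^\perp=I-\Pi.$$
These are self-adjoint projections, bounded on $L^s(\T^n)$ for $1<s<\infty$, and $\Pi v=0$ if and only if $\A v=0$. By a theorem of Rai\c t\u a \cite{Rai}, there is a homogeneous operator $\mathcal B$ of some order $b\ge1$ with $\operatorname{im}\mathcal B(\xi)=\ker\A(\xi)$ for $\xi\neq0$. Hence every $\A$-free $\phi\in C^\infty(\T^n,\V)$ of mean zero is of the form $\mathcal B\psi$, with $\psi$ smooth and periodic. For $\chi\in C_c^\infty(\R^n)$, the fields $\phi_N=N^{-b}\mathcal B(\chi\,\psi(N\cdot))$ then satisfy
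\begin{equation}\label{eq:osc}
\A\phi_N=0,\quad\int\phi_N=0,\quad\supp\phi_N\subset\supp\chi,\quad\|\phi_N-\chi\,\phi(N\cdot)\|_\infty\xrightarrow[N\to\infty]{}0.
\end{equation}

\emph{The Poisson semigroup.} Let $P_tu=p_t*u$, where $p_t(x)\approx t(t+|x|)^{-n-1}$ has Fourier transform $e^{-2\pi t|\xi|}$. Summing over dyadic balls gives
\begin{equation}\label{eq:nontang}
P_t|u|(x)\le C\big(1+|x-x'|/t\big)^nMu(x')\quad\text{for all }x,x'.
\end{equation}
If $m$ is smooth away from $0$ and homogeneous of degree one, then
\begin{equation}\label{eq:kernel}
\big|\mathcal F^{-1}\big(m\,e^{-2\pi t|\cdot|}\big)(x)\big|\le C\|m\|_{C^{n+2}(\mathbb S^{n-1})}(t+|x|)^{-n-1}.
\end{equation}
Indeed, by scaling we may take $t=1$, and then the frequencies $|\xi|\approx2^j$ contribute at most $C2^{j(n+1)}e^{-c2^j}(1+2^j|x|)^{-n-2}$. By Poisson summation, the corresponding multiplier on $\T^n$ acts by convolution with the same integrable kernel.

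\section{The case of exact constraints}\label{sec:exact}

In this section we study \RH{r}. We show that it holds for some $r>1$, that it is equivalent to a quasiconcavity inequality, and that it is necessary for \eqref{eq:ball}.

\subsection{A first gain of integrability}

\begin{proposition}\label{prop:gain}
Let $\K$ be a pointed closed convex cone with $\K\cap\Lambda_\A=\{0\}$. Then $\K$ satisfies \RH{r} for some $r>1$.
\end{proposition}

\begin{proof}
Let $v\in C^\infty(\T^n,\K)$ be $\A$-free and not identically zero. With $\rho$ as in \eqref{eq:rho}, put $u_t=P_tv$ and $\rho_t=\rho(u_t)$. For $t>0$ the field $u_t$ is $\A$-free with values in $\K\setminus\{0\}$, and $\rho_t(x)$ is a positive harmonic function of $(x,t)$. We write $\nabla$ for the gradient in $(x,t)$. Below, $1<r\le2$ and the constants do not depend on $r$.

For a unit vector $\omega\in\K$ consider the $0$-homogeneous symbol
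$$m_\omega(\xi)z=\rho(z)-\rho(\omega)\frac{\langle\A(\xi)z,\A(\xi)\omega\rangle}{|\A(\xi)\omega|^2}.$$
Since $|\A(\xi)\omega|\ge c|\xi|^\ell$, its derivatives on the sphere are bounded uniformly in $\omega$. It annihilates $\omega$ and agrees with $\rho$ on $\ker\A(\xi)$. Thus, at every nonzero frequency, $\rho_t$ coincides with $m_\omega(\D)(u_t-|u_t|\omega)$. Applying $\nabla P_t$ and using \eqref{eq:kernel}, we get
$$t|(\nabla\rho)_{2t}|\le CP_t\big|u_t-|u_t|\omega\big|.$$
Now $\big|z-|z|\omega\big|^2=2|z|(|z|-\langle z,\omega\rangle)$, so the Cauchy--Schwarz inequality gives
$$t^2|(\nabla\rho)_{2t}|^2\le C\,P_t|u_t|\,\big(P_t|u_t|-\langle u_{2t},\omega\rangle\big).$$
This holds at every $x$ and for every $\omega$, so we may choose $\omega=u_{2t}(x)/|u_{2t}(x)|$. We also have $P_t|u_t|\le\rho_{2t}\le C|u_{2t}|$ and $\rho_{2t}^{r-2}\le|u_{2t}|^{r-2}$. Therefore
\begin{equation}\label{eq:key}
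t^2\rho_{2t}^{r-2}|(\nabla\rho)_{2t}|^2\le C|u_{2t}|^{r-1}\big(P_t|u_t|-|u_{2t}|\big)\le C\big(P_t|u_t|^r-|u_{2t}|^r\big),
\end{equation}
where the last step uses the convexity of $s\mapsto s^r$ and Jensen's inequality.

Let $h(t)=\int_{\T^n}\rho_t^r$ and $N(t)=\int_{\T^n}|u_t|^r$. By harmonicity, $h''(t)=r(r-1)\int_{\T^n}\rho_t^{r-2}|(\nabla\rho)_t|^2$. Moreover $th'(t)\to0$ as $t\to0$ and as $t\to\infty$. Hence \eqref{eq:key} yields
$$h(0)-h(\infty)=\int_0^\infty th''(t)\dif t\le C(r-1)\int_0^\infty\big(N(t)-N(2t)\big)\frac{\dif t}t\le C(r-1)N(0).$$
Since $N(0)\le h(0)$ and $h(\infty)=(\int_{\T^n}\rho(v))^r$, the claim follows once $C(r-1)\le\frac12$.
\end{proof}

\subsection{Quasiconcave integrands}

We construct $G$ as a limit of quasiconcave envelopes, cf.\ \cite{FM}. The point is that these envelopes are monotone with respect to the cone, which gives bounds independent of the constant in \RH{r}.

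\begin{proof}[Proof of Theorem \ref{thm:qc}]
Suppose that $G$ exists and let $\K$ be admissible. Then $G(z)\approx|z|$ on $\K\setminus\{0\}$. Applying \eqref{eq:qc} to $v+\e e$, with $e\in\K\setminus\{0\}$, and letting $\e\to0$, we obtain \RH{r}. Hence $r\le q_{\max}$.

For the converse, first let $U$ be an open convex cone whose closure is admissible and satisfies \RH{r}. With $\rho$ as in \eqref{eq:rho} for $\overline U$, define
$$\Phi(z)=\sup\Big\{\int_{\T^n}\rho(v)^r:\ v\in C^\infty(\T^n,U),\ \A v=0,\ \int_{\T^n}v=z\Big\},\qquad z\in U.$$
This function is finite, positive and $r$-homogeneous. Adding constants to $v$ shows that $\Phi(z+z')\ge\Phi(z)$ for $z,z'\in U$. If $t>|z-z'|/\dist(z,\partial U)$, then $(1+t)z-z'\in U$, and so $\Phi(z')\le(1+t)^r\Phi(z)$. Thus
\begin{equation}\label{eq:lip}
\Phi(z')^{1/r}\le\Big(1+\frac{|z-z'|}{\dist(z,\partial U)}\Big)\Phi(z)^{1/r}\quad\text{for }z,z'\in U.
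\end{equation}
In particular $\Phi$ is continuous.

We claim that $\int\Phi(v)\le\Phi(\int v)$ for every $\A$-free $v\in C^\infty(\T^n,U)$. Fix $\e\in(0,1)$, divide $\T^n$ into closed cubes $Q_i$ with centres $x_i$, and let $z_i=(1-\e)v(x_i)$. If the cubes are small, then $v-z_i\in U$ on $Q_i$. Take smooth periodic $\A$-free fields $\phi^i$ of mean zero with $z_i+\phi^i\in U$, and cutoffs $\chi_i\in C_c^\infty(\inter Q_i,[0,1])$. On $Q_i$, the field
$$v+\chi_i\phi^i(N\cdot)=(v-z_i)+(1-\chi_i)z_i+\chi_i\big(z_i+\phi^i(N\cdot)\big)$$
lies in a compact subset of $U$ which does not depend on $N$. By \eqref{eq:osc}, $v+\sum_i\phi^i_N$ is a competitor for $\Phi(\int v)$ when $N$ is large. Letting $N\to\infty$ and using $\rho(v-z_i)\ge0$, we find
$$\Phi\Big(\int_{\T^n}v\Big)\ge\sum_i|\{\chi_i=1\}|\int_{\T^n}\rho(z_i+\phi^i)^r.$$
Taking the supremum over $\chi_i$ and $\phi^i$ turns the right-hand side into $(1-\e)^r\sum_i|Q_i|\Phi(v(x_i))$. The claim follows by refining the partition and letting $\e\to0$.

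Now let $r\le q_{\max}$. Choose $r_j\to r$ such that all admissible cones satisfy \RH{r_j}, and exhaust $\K^o$ by an increasing sequence of open convex cones $U_j$ with admissible closures. Fix $e\in U_1$, let $\Phi_j$ be the function associated with $(U_j,r_j)$, and put $G_j=(\Phi_j/\Phi_j(e))^{1/r_j}$. By \eqref{eq:lip}, the functions $\log G_j$ are locally equi-Lipschitz in $\K^o$, and they vanish at $e$. A subsequence of $G_j$ therefore converges locally uniformly to a positive $1$-homogeneous function $G$. Every field in \eqref{eq:qc} has compact range in $\K^o$, so the claim passes to the limit.
\end{proof}

\subsection{Optimality}

\begin{proof}[Proof of Theorem \ref{thm:main}(b)]
We may assume that $q_{\max}<q<\infty$. There are an admissible cone $\K$ and $\A$-free fields $v_j\in C^\infty(\T^n,\K)$ which are bounded in $L^1$ and satisfy $\|v_j\|_q\to\infty$. After adding a fixed nonzero element of $\K$, we may assume that they vanish nowhere. Let $z_j=\int v_j$ and let $\K'\Supset\K$ be admissible. Fix $\chi,\tilde\chi\in C_c^\infty(\B^n,[0,1])$ with $\chi=1$ on $\frac12\B^n$ and $\tilde\chi=1$ on $\supp\chi$.

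Apply \eqref{eq:osc} to $\phi=v_j-z_j$ and set $w_j=\tilde\chi z_j+\phi_N$. On $\supp\chi$, this field is uniformly close to $(1-\chi)z_j+\chi v_j(N\cdot)$, which lies in a compact subset of $\K\setminus\{0\}$. Hence, for $N=N(j)$ large, $w_j\in C_c^\infty(\B^n,\K')$ and $\|w_j\|_q\ge c\|v_j\|_q$. But $\A w_j=\A(\tilde\chi z_j)$ is bounded in $L^\infty$.
\end{proof}

\section{Mollification at a variable scale}\label{sec:moll}

In Sections \ref{sec:moll} to \ref{sec:end}, $\A$ has constant rank and $\K,\K'$ are admissible. The purpose of this section is to replace a local solution by a periodic one without leaving a slightly larger cone.

\subsection{A commutator estimate}

Let $\tau\colon\T^n\to(0,\infty)$ have Lipschitz constant at most $C(n)$. For periodic $u$ define
\begin{gather*}
Su(x)=\int_{\R^n}p_{\tau(x)}(x-y)u(y)\dif y,\qquad S^*u(x)=\int_{\R^n}p_{\tau(y)}(x-y)u(y)\dif y,\\
Tu(x)=\int_{\R^n}\frac{|\tau(x)-\tau(y)|}{(|x-y|+\tau(y))^{n+1}}|u(y)|\dif y.
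\end{gather*}
The operators $S$ and $S^*$ are adjoint to each other. They preserve closed convex cones, and $S^*$ is a contraction on $L^1(\T^n)$. The Lipschitz bound gives
\begin{equation}\label{eq:comp}
|x-y|+\tau(x)\approx|x-y|+\tau(y),
\end{equation}
so $Tu\le C(S|u|+S^*|u|)$. Since $|Su|\le CMu$, all three operators are bounded on $L^s(\T^n)$, $1<s<\infty$, uniformly in $\tau$.

\begin{lemma}\label{lem:comm}
For $u\in L^s(\T^n,\V)$ we have $|\Pi S^*u-S\Pi u|+|\Pi^\perp S^*u-S\Pi^\perp u|\le CTu$.
\end{lemma}

\begin{proof}
Let $\Gamma_t$ be the periodic kernel of $\Pi P_t$. Then
$$(\Pi S^*u-S\Pi u)(x)=\int_{\T^n}\big(\Gamma_{\tau(y)}-\Gamma_{\tau(x)}\big)(x-y)\,u(y)\dif y.$$
By \eqref{eq:kernel}, $|\partial_t\Gamma_t(x)|\le C\sum_{j\in\Z^n}(t+|x+j|)^{-n-1}$. We integrate in $t$ between $\tau(x)$ and $\tau(y)$ and use \eqref{eq:comp}. The same proof applies to $\Pi^\perp$.
\end{proof}

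\subsection{Periodization}

Let $Q_0$ be the cube of side $\frac1{10}$ centred at the origin.

\begin{lemma}\label{lem:per}
Let $\K\Subset\K'$ and $1<s<\infty$. Suppose that $v\in C^\infty(\R^n,\K)$ satisfies $\A v=\Div^\ell f$ in the interior of $5Q_0$, with $f\in L^s(5Q_0)$. Then there is $w\in C(\T^n,\K')$ such that $|v|\le C|w|$ on $3Q_0$ and, for $p\in\{1,s\}$,
$$\|w\|_p\le C\big(\|v\|_{L^p(5Q_0)}+\|f\|_{L^p(5Q_0)}\big),\qquad\|\Pi w\|_s\le C\|f\|_{L^s(5Q_0)}.$$
\end{lemma}

\begin{proof}
Let $\mathfrak m=\|v\|_{L^1(5Q_0)}+\|f\|_{L^1(5Q_0)}$, which we may assume to be positive. Fix $\chi\in C_c^\infty(\inter 5Q_0,[0,1])$ with $\chi=1$ near the closure of $4Q_0$, and regard $u=\chi v$ as a field on $\T^n$. By the Leibniz rule,
$$\A u=\Div^\ell(\chi f)+\sum_{|\alpha|<\ell}\partial^\alpha h_\alpha,\qquad\|h_\alpha\|_1\le C\mathfrak m,\quad\supp h_\alpha\subset\supp\D\chi.$$
Hence $\Pi u=g+g_0$, where $g=\mathcal G\Div^\ell(\chi f)$ satisfies $\|g\|_s\le C\|f\|_{L^s(5Q_0)}$ and $g_0=\sum\mathcal G\partial^\alpha h_\alpha$. We choose
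$$\tau=\tau_0+\zeta^{n+1},\qquad\zeta=\dist(\cdot,4Q_0+\Z^n),$$
with $\tau_0\in(0,1]$. No constant below depends on $\tau_0$.

For each $c>0$, the periodic kernel of $P_t\mathcal G\partial^\alpha$ is bounded on $\{(x,t):t+\dist(x,\Z^n)\ge c\}$. For $t\ge c/2$ this is clear from the Fourier series. Otherwise it follows by Poisson summation, because the symbols, cut off near $\xi=0$, are symbols of order zero uniformly in $t$, and so their kernels decay rapidly away from the origin. At every point $x$, either $\tau(x)$ or the distance on $\T^n$ from $x$ to $\supp\D\chi$ is bounded below by a fixed constant. Therefore $|Sg_0|\le C\mathfrak m$.

For every $\e>0$, Young's inequality gives
$$|\tau(x)-\tau(y)|\le\e\tau(y)+C_\e|\zeta(x)-\zeta(y)|^{n+1}\le\e\tau(y)+C_\e\min\{1,|x-y|\}^{n+1},$$
and so $Tu\le C\e S^*|u|+C_\e\mathfrak m$. Fix a unit vector $e\in\K$ and set
$$w=\Pi^\perp S^*u+Sg+C_1\mathfrak m e,\qquad\tilde w=S^*u+C_1\mathfrak m e.$$
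Then $\tilde w$ is $\K$-valued and $|\tilde w|\approx S^*|u|+C_1\mathfrak m$. By Lemma \ref{lem:comm},
$$|w-\tilde w|=|S\Pi u-\Pi S^*u-Sg_0|\le C\e S^*|u|+C_\e\mathfrak m\le\sigma|\tilde w|$$
if $\e$ is small and then $C_1$ is large. By \eqref{eq:sigma}, $w$ is $\K'$-valued and $|w|\approx S^*|u|+\mathfrak m$. This gives the bounds on $\|w\|_p$, while $\Pi w=\Pi Sg$ gives the bound on $\|\Pi w\|_s$. Finally, $S^*|u|\ge P_{\tau_0}(1_{4Q_0}|v|)\ge|v|-\mathfrak m$ on $3Q_0$ if $\tau_0$ is small enough.
\end{proof}

\begin{corollary}\label{cor:gehring}
If $\K\Subset\K'$ and $\K'$ satisfies \RH{r} with $1<r<\infty$, then $\K$ satisfies \RH{r+\delta} for some $\delta>0$.
\end{corollary}

\begin{proof}
Let $v\in C^\infty(\T^n,\K)$ be $\A$-free. By Lemma \ref{lem:per} with $f=0$ and by scaling, $(|v|^r)_{3Q}^{1/r}\le C(|v|)_{5Q}$ for every cube $Q\subset\R^n$. Gehring's lemma \cite[Section 6.4]{Giu} then provides $\delta$ and $C'$, depending only on $n$, $r$ and $C$, such that $(|v|^{r+\delta})_Q^{1/(r+\delta)}\le C'(|v|^r)_{2Q}^{1/r}$. We take $Q=[0,1]^n$ and use \RH{r}.
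\end{proof}

\section{Elliptic estimates for constant rank operators}\label{sec:est}

Throughout this section $\K\Subset\K'$, the cone $\K'$ satisfies \RH{r} with $1<r<\infty$, and $1<s<\infty$. We first show that \RH{r} is stable under perturbations of the equation, and then iterate this fact over all scales.

\subsection{Stability of the reverse H\"older inequality}

\begin{proposition}\label{prop:stable}
There is a constant $C$, and for each $\eta\in(0,1)$ a constant $C_\eta$, such that for all $w\in L^s(\T^n,\K)$ and all measurable $E\subset\T^n$,
$$\int_E|w|\dif x\le C|E|^{1/r'}\|w\|_1+\eta\|w\|_s+C_\eta\|\Pi w\|_s.$$
\end{proposition}

\begin{proof}
Constants denoted by $C$ are independent of $\eta$, $E$, $w$ and of the parameters $L,\e,\delta,\tau_0$ below. It suffices to prove the estimate with $C\eta$ in place of $\eta$.

\textbf{Step 1: duality.} Let $\rho=\langle a,\cdot\rangle$ be as in \eqref{eq:rho} for $\K'$, and put $F=(C_1|E|^{1/r'}-1_E)a$. If $C_1$ is large, \RH{r} and H\"older's inequality show that $\int\langle F,u\rangle\ge0$ for all $u$ in the cone
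$$\mathcal C=\{u\in L^s(\T^n,\K'):\Pi u=0\}.$$
Let $\K'^*$ be the dual cone of $\K'$. Then $\mathcal C$ is the dual of the convex cone $L^{s'}(\T^n,\K'^*)+\Pi L^{s'}$, so by the Hahn--Banach theorem $F$ lies in the closure of the latter. Thus
$$F=k+\psi+F_0,\qquad k\in L^{s'}(\T^n,\K'^*),\quad\Pi^\perp\psi=0,\quad\|F_0\|_{s'}\le\eta.$$
By \eqref{eq:sigma},
\begin{equation}\label{eq:coerc}
\langle k,z\rangle\ge\sigma|k||z|\quad\text{for all }z\in\K.
\end{equation}
Since $\psi$ has mean zero and $|F|\le C$, integrating \eqref{eq:coerc} with a fixed $z\ne0$ shows that $\kappa=1+|k|$ satisfies $\|\kappa\|_1\le C$. We have no bound on $\|\kappa\|_{s'}$, so we will mollify $\kappa$ where it is large.

\textbf{Step 2: truncation.} Let $\Omega=\{M\kappa>L\}$, with $L$ so large that $|\Omega\cap[0,1]^n|\le\eta^{s'}$. By the weak type estimate, $L$ depends on $\eta$ but not on $E$ or $k$. For $\delta,\tau_0\in(0,1]$ put
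$$d=\dist(\cdot,\R^n\setminus\Omega),\qquad\tau=\tau_0+\delta d.$$
For a periodic function $t$ on $\Omega$ let $H_t(x)=\int_\Omega p_{t(y)}(x-y)\kappa(y)\dif y$. We claim that, for $0<\theta\le1$,
\begin{equation}\label{eq:H}
t\ge\theta d\quad\implies\quad\|H_t\|_{s'}\le C\theta^{-n}L.
\end{equation}
Indeed, each dyadic Whitney cube $W$ of $\Omega$ satisfies $\int_W\kappa\le CL|W|$, since it is within a distance $Cl(W)$ of a point where $M\kappa\le L$. For periodic $\phi\ge0$ and $y\in W$, \eqref{eq:nontang} gives $P_{t(y)}\phi(y)\le C\theta^{-n}\inf_WM\phi$. Summing over $W\subset[0,1]^n$,
$$\int_{\T^n}H_t\phi=\sum_W\int_W\kappa(y)P_{t(y)}\phi(y)\dif y\le C\theta^{-n}L\int_{\T^n}M\phi\le C\theta^{-n}L\|\phi\|_s,$$
which proves \eqref{eq:H}. Outside $\Omega$ we have $\kappa\le L$ a.e., and everywhere $|\psi|\le C\kappa+|F_0|$. Hence
\begin{equation}\label{eq:Spsi}
\|S^*\psi\|_{s'}\le C\delta^{-n}L.
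\end{equation}

\textbf{Step 3: the commutator.} Let $\e\in(0,1)$. We split the integral defining $T\kappa(x)$ into two parts. The set where $|d(x)-d(y)|\le\e d(y)$ contributes at most $C\e S^*\kappa(x)$. On its complement we have $d(x)+d(y)\le C_\e|x-y|$, and so
$$\frac{|\tau(x)-\tau(y)|}{|x-y|^{n+1}}\le C_\e\delta\big(1_\Omega(x)p_{d(x)}(x-y)+1_\Omega(y)p_{d(y)}(x-y)\big).$$
By \eqref{eq:nontang}, $P_{d(x)}\kappa(x)\le CL$ for $x\in\Omega$. Therefore
$$T\kappa\le C\e S^*\kappa+C_\e\delta(L+H_d).$$
Since $\Pi^\perp\psi=0$, Lemma \ref{lem:comm} gives $|\Pi^\perp S^*\psi|\le CT\psi\le CT\kappa+CTF_0$. Using \eqref{eq:H} with $\theta=1$, and the boundedness of $S^*$ and $T$ on $L^{s'}$, we obtain
$$|\Pi^\perp S^*\psi|\le C\e S^*|k|+R,\qquad\|R\|_{s'}\le C(\e+\eta)+C_\e\delta L.$$
We fix $\e\le\eta$ with $C\e\le\sigma$, and then $\delta$ with $C_\e\delta L\le\eta$. Thus
\begin{equation}\label{eq:absorb}
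|\Pi^\perp S^*\psi|\le\sigma S^*|k|+R,\qquad\|R\|_{s'}\le C\eta.
\end{equation}

\textbf{Step 4: conclusion.} We have the identity
$$\int\langle S^*F,w\rangle=\int\langle S^*k+\Pi^\perp S^*\psi,w\rangle+\int\langle S^*F_0,w\rangle+\int\langle S^*\psi,\Pi w\rangle.$$
As $w$ is $\K$-valued, \eqref{eq:coerc} gives $\langle S^*k,w\rangle\ge\sigma|w|S^*|k|$. By \eqref{eq:Spsi} and \eqref{eq:absorb},
$$\int\langle S^*F,w\rangle\ge-C\eta\|w\|_s-C\delta^{-n}L\|\Pi w\|_s.$$
Finally, $S^*F=S^*(1_\Omega F)+P_{\tau_0}(1_{\Omega^c}F)$ and $\|1_\Omega F\|_{s'}\le C\eta$. Hence $\|S^*F-F\|_{s'}\le C\eta$ for small $\tau_0$, and we may replace $S^*F$ by $F$ in the last inequality. Since $\int\langle F,w\rangle\le C|E|^{1/r'}\|w\|_1-\int_E|w|$, the proof is complete.
\end{proof}

For $v\in C^\infty(\R^n,\K)$ and a cube $Q$, set
$$\beta(Q)=\inf\big\{(|f|^s)_{5Q}^{1/s}:\A v=\Div^\ell f\text{ in }\inter5Q\big\}.$$

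\begin{corollary}\label{cor:local}
There is a constant $C$, and for each $\eta\in(0,1)$ a constant $C_\eta$, such that for all $v\in C^\infty(\R^n,\K)$, all cubes $Q$ and all measurable $E\subset3Q$,
$$\frac1{|Q|}\int_E|v|\le C\Big(\frac{|E|}{|Q|}\Big)^{1/r'}(|v|)_{5Q}+\eta\,(|v|^s)_{5Q}^{1/s}+C_\eta\,\beta(Q).$$
\end{corollary}

\begin{proof}
By scaling we may take $Q=Q_0$. Choose $\K''$ with $\K\Subset\K''\Subset\K'$. Lemma \ref{lem:per} provides a $\K''$-valued field $w$, to which we apply Proposition \ref{prop:stable} for the pair $\K''\Subset\K'$.
\end{proof}

\subsection{Elliptic estimates}

Let $v\in C_c^\infty(\R^n,\K)$. For $\lambda>0$ let $\mathcal Q_\lambda$ be the family of maximal dyadic cubes $Q$ with $(|v|)_{3Q}>\lambda$. Their union is $\Omega_\lambda=\{v^*>\lambda\}$, where $v^*(x)$ is the supremum of $(|v|)_{3Q}$ over dyadic cubes $Q\ni x$. Note that $|v|\le v^*\le CMv$. If $Q\in\mathcal Q_\lambda$ has parent $\hat Q$, then $5Q\subset3\hat Q$, and so $(|v|)_{5Q}\le C\lambda$.

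Applying Vitali's covering lemma to the cubes $3Q$, we find for each dyadic cube $R$ a set $E\subset3R$ with
\begin{equation}\label{eq:vitali}
\sum_{Q\in\mathcal Q_\lambda,\,Q\subset R}|Q|\le C|E|,\qquad\lambda|E|\le\int_E|v|.
\end{equation}

\begin{proposition}\label{prop:goodlambda}
Let $1<s<q<r$. There are $\gamma,C>0$ such that, for all $v\in C_c^\infty(\R^n,\K)$,
$$\|v\|_q^q\le C\int_0^\infty\lambda^{q-1}\sum_{Q\in\mathcal B_\lambda}|Q|\dif\lambda,\qquad\mathcal B_\lambda=\{Q\in\mathcal Q_\lambda:\beta(Q)>\gamma\lambda\}.$$
\end{proposition}

\begin{proof}
Let $L>1$ and $\eta\in(0,1)$, and put $\gamma=L^{1-r}/C_\eta$. Consider a cube $Q\in\mathcal Q_\lambda\setminus\mathcal B_\lambda$ such that
\begin{equation}\label{eq:good}
\eta\,(|v|^s)_{5Q}^{1/s}\le L^{1-r}\lambda.
\end{equation}
Let $E\subset3Q$ be given by \eqref{eq:vitali} at level $L\lambda$, and let $\theta=|E|/|Q|$. Corollary \ref{cor:local} gives $L\theta\le C\theta^{1/r'}+2L^{1-r}$, whence $\theta\le CL^{-r}$. Thus $|\Omega_{L\lambda}\cap Q|\le CL^{-r}|Q|$. The cubes which violate \eqref{eq:good} are contained in $\{M_sv>cL^{1-r}\lambda/\eta\}$. Altogether,
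$$|\Omega_{L\lambda}|\le CL^{-r}|\Omega_\lambda|+\big|\{M_sv>cL^{1-r}\lambda/\eta\}\big|+\sum_{Q\in\mathcal B_\lambda}|Q|,$$
with $c$ and $C$ independent of $L$ and $\eta$. We integrate against $q\lambda^{q-1}\dif\lambda$ and use the bound $\|M_sv\|_q\le C\|v^*\|_q$:
$$\|v^*\|_q^q\le C\big(L^{q-r}+L^{rq}\eta^q\big)\|v^*\|_q^q+qL^q\int_0^\infty\lambda^{q-1}\sum_{Q\in\mathcal B_\lambda}|Q|\dif\lambda.$$
Since $\|v^*\|_q<\infty$, the first term is absorbed by taking $L$ large and then $\eta$ small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}(a)]
If $q_{\max}<\infty$, every admissible cone satisfies \RH{r} for some $r>q_{\max}$, which depends on the cone. For $q_{\max}=1$ this is Proposition \ref{prop:gain}. For $q_{\max}>1$ it follows from Theorem \ref{thm:qc} and Corollary \ref{cor:gehring}. Given $\K$, we choose an admissible $\K'\Supset\K$ and let $\bar q$ be such an exponent for $\K'$. If $q_{\max}=\infty$, then $\K'$ satisfies \RH{r} for all finite $r$, and we put $\bar q=\infty$.

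Let $1<s<q<\bar q$ and $\A v=\Div^\ell f$ with $f\in L^q(\R^n)$. Every cube of $\mathcal B_\lambda$ is contained in $\{M_sf>c\gamma\lambda\}$. Proposition \ref{prop:goodlambda} therefore gives $\|v\|_q\le C\|M_sf\|_q\le C\|f\|_q$, which is \eqref{eq:neg}.

Estimate \eqref{eq:crit} follows from the embedding $L^p\subset\dot W^{-\ell,p^{*\ell}}$, valid for $1<p<n/\ell$. Estimate \eqref{eq:ball} follows from \eqref{eq:poinc} if $q>1$, and then from H\"older's inequality if $q=1$.
\end{proof}

\begin{remark}
Whenever \eqref{eq:neg} holds, we may apply it to mollifications of the nearest point projection of $v$ onto $\K$. This gives an inequality of Korn type for unconstrained fields:
$$\|v\|_q\le C\big(\|\A v\|_{\dot W^{-\ell,q}}+\|\dist(v,\K)\|_q\big)\quad\text{for }v\in C_c^\infty(\R^n,\V).$$
\end{remark}

\section{The endpoint $p=1$}\label{sec:end}

In this section $\ell=1$. The role of cancellation is played by a Hardy inequality, which we obtain by slicing.

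\begin{lemma}\label{lem:hardy}
For $u\in C_c^\infty(\R^n,\K)$ and $y\in\R^n$ we have
$\displaystyle\int_{\R^n}\frac{|u(x)|}{|x-y|}\dif x\le C\|\A u\|_1$.
\end{lemma}

\begin{proof}
For $|\xi|=1$ let $U(t)=\int_{\{x\cdot\xi=t\}}u\dif\mathcal H^{n-1}\in\K$. Tangential derivatives integrate to zero, so $\A(\xi)U'(t)=\int_{\{x\cdot\xi=t\}}\A u\dif\mathcal H^{n-1}$. Since $\K$ is pointed and $\K\cap\Lambda_\A=\{0\}$,
$$\int_{\{x\cdot\xi=t\}}|u|\dif\mathcal H^{n-1}\le C|U(t)|\le C|\A(\xi)U(t)|\le C\|\A u\|_1.$$
We take $t=y\cdot\xi$ and average over $\xi\in\mathbb S^{n-1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:endpoint}]
Let $q=\frac n{n-1}$ and $1<s<q$. Since $q\le q_{\max}<\bar q$, or else $q_{\max}=\infty$, Proposition \ref{prop:goodlambda} applies. Let $\mu=|\A v|\dif x$, normalized so that $\mu(\R^n)\le1$. We must show that $\|v\|_q\le C$. For a dyadic cube $R$ put
$$\nu(R)=l(R)^{1-n}\mu(5R),\qquad b(R)=\frac1{l(R)}\int_{3R}|v|.$$

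\textbf{Step 1: selection of cubes.} The field $f=\D\Delta^{-1}(1_{5Q}\A v)$ is bounded by $C|\cdot|^{1-n}*(1_{5Q}\mu)$. As $s<\frac n{n-1}$, this shows that $\beta(Q)\le C\nu(Q)$. Hence $\nu(Q)>\gamma'\lambda$ for all $Q\in\mathcal B_\lambda$, with a fixed $\gamma'>0$.

Given $Q\in\mathcal B_\lambda$, let $R$ be the largest dyadic cube containing $Q$ with $\nu(R)>\gamma'\lambda$. Its ancestor $R'$ of side $8l(R)$ satisfies $15R\subset3R'$, $\nu(R')\le\gamma'\lambda$ and $(|v|)_{3R'}\le\lambda$. Therefore
\begin{equation}\label{eq:doubling}
\mu(15R)+\frac1{l(R)}\int_{15R}|v|\le C\lambda\,l(R)^{n-1}\le C_2\,\mu(5R).
\end{equation}
Let $\mathcal R$ be the family of all dyadic cubes with $\mu(5R)>0$ for which the left-hand side of \eqref{eq:doubling} is at most $C_2\mu(5R)$. By \eqref{eq:vitali},
$$\sum_{Q\in\mathcal B_\lambda}|Q|\le\frac C\lambda\sum_{R\in\mathcal R,\ \nu(R)>\gamma'\lambda}\int_{3R}|v|.$$
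We insert this in Proposition \ref{prop:goodlambda} and integrate in $\lambda$. Since $(n-1)(q-1)=1$,
\begin{equation}\label{eq:sum}
\|v\|_q^q\le C\sum_{R\in\mathcal R}\nu(R)^{q-1}\int_{3R}|v|=C\sum_{R\in\mathcal R}\mu(5R)^{q-1}b(R).
\end{equation}

\textbf{Step 2: summation.} For $j\ge0$ let $\mathcal R_j=\{R\in\mathcal R:2^{-j-1}<\mu(5R)\le2^{-j}\}$. We claim that
\begin{equation}\label{eq:chain}
\sum_{R\in\mathcal R_j,\ y\in5R}b(R)\le C2^{-j}\quad\text{for every }y\in\R^n.
\end{equation}
It suffices to treat finitely many of these cubes. Let $R_0$ be a largest one. Then $3R\subset13R_0$ for all of them. There are boundedly many of each size, and $|x-y|\le Cl(R)$ for $x\in3R$, so
$$\sum_R\frac{1_{3R}(x)}{l(R)}\le\frac{C\,1_{13R_0}(x)}{|x-y|}.$$
Take $\chi\in C_c^\infty(15R_0,[0,1])$ with $\chi=1$ on $13R_0$ and $|\D\chi|\le C/l(R_0)$. Lemma \ref{lem:hardy} and the definition of $\mathcal R$ give $\sum_Rb(R)\le C\|\A(\chi v)\|_1\le C\mu(5R_0)$, which proves \eqref{eq:chain}.

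Integrating \eqref{eq:chain} with respect to $\mu$ yields $\sum_{R\in\mathcal R_j}\mu(5R)b(R)\le C2^{-j}$, and so $\sum_{R\in\mathcal R_j}b(R)\le C$. By \eqref{eq:sum}, $\|v\|_q^q\le C\sum_{j\ge0}2^{-j(q-1)}\le C$.
\end{proof}

\begin{remark}\label{rmk:higher}
Theorem \ref{thm:endpoint} has no direct analogue for $\ell=2$. For $n\ge4$ we have $q_{\max}(\Div^2,\inter\Gamma_2^*)=2\ge\frac n{n-2}$. However, $\Div^2(u\,\mathrm{Id})=\Delta u$, and mollifications of $u=\chi|x|^{2-n}$, with $\chi\ge0$ a cutoff, violate \eqref{eq:crit} with $p=1$.
\end{remark}

\section{General operators and cones}\label{sec:gen}

In this last section $\A$ need not have constant rank. We reduce Theorem \ref{thm:general} to Theorem \ref{thm:main} by composing $\A$ with another operator, and then give the counterexample.

\subsection{Elliptic estimates}

\begin{proof}[Proof of Theorem \ref{thm:general}]
We use repeatedly that, for a homogeneous operator $\mathcal N$ of order $j$,
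\begin{equation}\label{eq:compose}
\|\mathcal Nh\|_{\dot W^{-\ell-j,q}}\le C\|h\|_{\dot W^{-\ell,q}}.
\end{equation}

\textbf{(a) implies (b) for pointed cones.} We may assume that $\K\ne\{0\}$. The set $\Sigma=\K\cap\{\rho=1\}$ is compact and convex, and $0\notin\A(\xi)\Sigma$ for $|\xi|=1$. Let $b_0(\xi)$ be the point of $\A(\xi)\Sigma$ nearest to the origin. Then $b_0$ is continuous on the sphere, $b_0(-\xi)=(-1)^\ell b_0(\xi)$, and
$$\langle b_0(\xi),\A(\xi)z\rangle\ge|b_0(\xi)|^2\ge c>0\quad\text{for }z\in\Sigma.$$
Approximate $b_0$ uniformly on the sphere by a polynomial $b$ of the same parity. Multiplying its monomials by powers of $|\xi|^2$, we may take $b$ homogeneous. The scalar-valued operator $\tilde\A$ with symbol $\tilde\A(\xi)z=\langle b(\xi),\A(\xi)z\rangle$ then satisfies $\tilde\A(\xi)z>0$ for $z\in\Sigma$ and $\xi\ne0$. In particular it has constant rank one. The open convex cone
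$$\K^o=\{z:\tilde\A(\xi)z>0\text{ for all }|\xi|=1\}$$
is disjoint from $\Lambda_{\tilde\A}$ and contains $\K\setminus\{0\}$. Theorem \ref{thm:main}(a) for $\tilde\A$, together with \eqref{eq:compose}, gives (b).

\textbf{(a) implies (b) in general.} Let $\V_0=\K\cap(-\K)\neq\{0\}$. Then $\K=\V_0+\K_1$, where $\K_1=\K\cap\V_0^\perp$ is pointed, and we write $v=v_0+v_1$ accordingly. By (a), $\A_0(\xi)=\A(\xi)|_{\V_0}$ is injective for $\xi\neq0$. The homogeneous polynomial
$$\mathcal N=\det(\A_0^\top\A_0)\,I-\A_0\operatorname{adj}(\A_0^\top\A_0)\A_0^\top$$
is, at each $\xi\ne0$, a positive multiple of the orthogonal projection onto $(\A(\xi)\V_0)^\perp$. If $z_1\in\K_1$ and $\mathcal N(\xi)\A(\xi)z_1=0$, then $z_0+z_1\in\K\cap\ker\A(\xi)$ for some $z_0\in\V_0$, and so $z_1=0$. The pointed case thus applies to $\mathcal N\A$ and $\K_1$. Since $\mathcal N\A v_1=\mathcal N\A v$, we obtain $\|v_1\|_q\le C\|\A v\|_{\dot W^{-\ell,q}}$ for $1<q<\bar q$. Finally $\A_0$ is elliptic, so Mikhlin's theorem gives
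$$\|v_0\|_q\le C\|\A v_0\|_{\dot W^{-\ell,q}}\le C\big(\|\A v\|_{\dot W^{-\ell,q}}+\|v_1\|_q\big).$$

\textbf{(c) implies (a).} Suppose that $0\ne z\in\K\cap\ker\A(\xi)$. After a rotation, $\xi=e_1$. Let $v_\e(x)=\varphi(x_1/\e)\chi(x_2,\dots,x_n)z$, where $\varphi,\chi\geq0$ are nonzero test functions with small supports. Then $\|v_\e\|_q=c\,\e^{1/q}$. Each nonzero term of $\A v_\e$ contains a derivative $\partial_j$ with $j\ge2$. Choose $p\in[1,q)$ with $q<p^*$. By \eqref{eq:compose} and \eqref{eq:poinc},
$$\|\A v_\e\|_{\dot W^{-\ell,q}}\le C\sum_{j\ge2}\|\partial_jv_\e\|_{\dot W^{-1,q}}\le C\sum_{j\ge2}\|\partial_jv_\e\|_p\le C\e^{1/p},$$
so \eqref{eq:neg} fails as $\e\to0$. Since (b) trivially implies (c), the three conditions are equivalent.

\textbf{Measures.} Let $1<q<\min\{\bar q,\frac n{n-1}\}$. Suppose that $v$ is smooth, $\K$-valued and $\A$-free in a ball $B$, and let $0\le\chi\in C_c^\infty(B)$. Then $\A(\chi v)=\sum_{|\alpha|<\ell}\partial^\alpha h_\alpha$ with $h_\alpha$ supported in $B$ and $\|h_\alpha\|_1\le C\|v\|_{L^1(B)}$. Moreover $\A(\chi v)$ annihilates the polynomials of degree less than $\ell$. As $q'>n$, Morrey's inequality gives $\|\A(\chi v)\|_{\dot W^{-\ell,q}}\le C\|v\|_{L^1(B)}$, and hence $\|\chi v\|_q\le C\|v\|_{L^1(B)}$. We apply this to mollifications of the measure, which are $\K$-valued by convexity.
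\end{proof}

\subsection{A counterexample}

\begin{proof}[Proof of Proposition \ref{prop:false}]
Write $x=(x',x_3)\in\R^3$, let $\V$ be the space of symmetric $2\times2$ matrices, and let
$$\A v=(\Div_{x'}v,\ \partial_3v).$$
The kernel of $\A(\xi)$ is trivial if $\xi_3\ne0$ and one-dimensional otherwise, and $\Lambda_\A$ consists of the singular matrices. We take for $\K^o$ the cone of positive definite matrices.

Every $v\in C_c^\infty(\B^3,\V)$ satisfies $\|v\|_\infty\le2\|\partial_3v\|_\infty$. So \eqref{eq:ball} with $p=\infty$ never fails, and the second property in Conjecture \ref{conj} forces $q_{\max}=\infty$. The first property would then give \eqref{eq:ball} with $p=2$ and $q=4<2^*=6$, for every admissible cone.

Consider the planar field $A=\operatorname{cof}\D^2|x'|^{3/2}$. It is divergence-free and has eigenvalues $\frac32|x'|^{-1/2}$ and $\frac34|x'|^{-1/2}$. Thus it lies in $L^2_{\mathrm{loc}}\setminus L^4_{\mathrm{loc}}$ and takes values in the admissible cone $\K=\{\lambda_{\max}\le2\lambda_{\min}\}$. Let $A_\e$ be its mollifications and let $0\le\chi\in C_c^\infty(\B^3)$ with $\chi(0)>0$. The fields $v_\e=\chi(x)A_\e(x')$ belong to $C_c^\infty(\B^3,\K)$ and satisfy $\|\A v_\e\|_2\le C$, while $\|v_\e\|_4\to\infty$.
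\end{proof}

\end{document}
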